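\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\def\FF{\mathbb{F}}
\def\FFF{\overline{\mathbb{F}}}
\def\NN{\mathbb{N}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\bV{\mathbf{V}}
\def\bJ{\mathbf{J}}
\def\bv{\mathbf{v}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fn{\mathfrak{n}}
\def\fsl{\mathfrak{sl}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lm}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\title[Supersingular representations of $SL_n(F)$]{Uncountable families of supersingular representations of $SL_n(F)$ in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

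\begin{document}

\begin{abstract}
Let $F=\FF_q((t))$ have characteristic $p$, and let $n\geq\max(3,p)$ with $(n,p)\neq(3,2)$. We construct explicitly a continuum of absolutely irreducible admissible supersingular representations of $SL_n(F)$ over the finite field $\FF_q$, and others over $\FFF_p$ that descend to no finite field. When $p$ divides $n$, we obtain an uncountable packet whose members are contained in no smooth representation of $GL_n(F)$. The main tool is an analogue for loop groups of Steinberg's restriction theorem.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $F$ be a non-archimedean local field of residue characteristic $p$. Building on the work of Barthel--Livn\'e \cite{BL} and Breuil \cite{Br}, Abdellatif \cite[Th\'eor\`eme 3]{Abd} (see also \cite{Che}) showed that $SL_2(\QQ_p)$ has exactly $p$ supersingular representations over $\FFF_p$. Each has a single line of pro-$p$-Iwahori invariants, and they form packets of size $1$ or $2$ that match projective Galois representations. For a general reductive group, the classification of irreducible admissible representations reduces to that of the supersingular ones \cite{AHHV}, and one would like to know how much of this picture remains.

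In rank one, the representations can be built by gluing along the Bruhat--Tits tree \cite{Pas}, and there can be many more of them than Galois representations \cite{BP}. This method is not available in higher rank, where much less is known. Admissible supersingular representations exist when $F$ has characteristic $0$ \cite{HKV}, but the proof does not describe them. The irreducible non-admissible representations of \cite{GLS,LS,Koz} are obtained in higher rank by parabolic induction from rank one. One could therefore still hope that the admissible supersingular representations of a simple group of higher rank are rigid: countable in number over $\FFF_p$, defined over finite fields, and grouped in finite packets. This paper shows that all three properties can fail when $F$ has characteristic $p$.

\subsection*{Presentation of the main results}

From now on $F=\FF_q((t))$, $n\geq3$ and $G=SL_n(F)$. We write $I(1)$ for the standard pro-$p$-Iwahori subgroup of $G$. Coefficients lie in an algebraically closed field $k\supset\FF_q$.

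\begin{thm}\label{families}
Suppose that $n\geq p$ and $(n,p)\neq(3,2)$. There is a family $(\pi_a)_{a\in k^{\NN}}$ of irreducible admissible supersingular representations of $G$ with the following properties.
\begin{enumerate}
\item The $\pi_a$ are pairwise non-isomorphic. The spaces $\pi_a^{I(1)}$ have dimension $1$ and are all isomorphic as Hecke modules.
\item If $a\in\FF_q^{\NN}$, then $\pi_a$ is defined over $\FF_q$. Thus $G$ has $2^{\aleph_0}$ absolutely irreducible admissible supersingular representations over $\FF_q$.
\item If the terms of $a$ generate $\FFF_p$, then $\pi_a$ is not defined over any finitely generated field.
\item No $\pi_a$ is finitely presented: the kernel of $\textup{c-ind}_{I(1)}^G\mathbf{1}\twoheadrightarrow\pi_a$ is not finitely generated.
\end{enumerate}
\end{thm}

It is asked in \cite{AHHVq} whether every irreducible admissible representation is defined over a field of finite type over $\FF_p$. By (3) the answer is negative, even for supersingular representations of split simple groups of arbitrarily large rank.

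The $\pi_a$ come from a construction valid for all $n\geq3$ and all $p$. Let $\Lambda_i$ ($i\in\ZZ/n$) be the fundamental weights of affine $\fsl_n$. We call a non-zero weight $\lambda=\sum\lambda_i\Lambda_i$ \emph{suitable} if
\begin{itemize}
\item $0\leq\lambda_i\leq p-1$ for all $i$;
\item $\lambda_j=0$ for at least one $j$;
\item the level $\ell=\sum\lambda_i$ is divisible by $p-1$.
\end{itemize}
To $\lambda$ we attach an explicit highest weight module $V$ over $k$, with largest proper graded submodule $J$. The changes of variable $t\mapsto t+a_1t^2+\cdots$ and the matrices $\diag(u,1,\dots,1)$, $u\in1+tk[[t]]$, generate a group $\Gamma$ that acts on $V$. For a family $\gamma=(\gamma_\tau)$ of elements of $\Gamma$, indexed by the embeddings $\tau:\FF_q\to k$, the group $G$ acts on
$$\pi(\lambda,\gamma):=\bigotimes_\tau V/\gamma_\tau J .$$

\begin{thm}\label{restriction}
Let $\lambda$ be a suitable weight.
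\begin{enumerate}
\item The representation $\pi(\lambda,\gamma)$ is irreducible, admissible and supersingular. Its $I(1)$-invariants form a line, on which the Hecke algebra acts by a character independent of $\gamma$.
\item We have $\pi(\lambda,\gamma)\simeq\pi(\lambda,\gamma')$ if and only if $\gamma_\tau J=\gamma'_\tau J$ for all $\tau$.
\end{enumerate}
\end{thm}

When $p$ does not divide $n$, Theorem \ref{families} passes easily to $GL_n(F)$.

\begin{cor}\label{gln}
Suppose that $n>p$, $p\nmid n$ and $(n,p)\neq(3,2)$. Then $GL_n(F)$ has $2^{\aleph_0}$ pairwise non-isomorphic irreducible admissible supersingular representations over $\FFF_p$ with a common central character, and some of them are not defined over any finite field.
\end{cor}

When $p$ divides $n$, the relation between the two groups changes. For $n=2$, a smooth irreducible representation of $SL_2(F)$ with a central character is contained in a smooth irreducible representation of $GL_2(F)$, provided that the characteristic is not $2$ \cite[Proposition 3]{Abd}. The corresponding hypothesis for $SL_n$ cannot be removed.

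\begin{thm}\label{packets}
Suppose that $p$ divides $n$.
\begin{enumerate}
\item The conjugates of $\pi_0$ under $GL_n(F)$ form $2^{\aleph_0}$ isomorphism classes.
\item No smooth representation of $GL_n(F)$ contains $\pi_0$ in its restriction to $G$.
\item There is an irreducible admissible representation of $GL_n(F)$ whose restriction to $G$ has $\pi_0$ as a quotient and has no irreducible subrepresentation.
\end{enumerate}
\end{thm}

\subsection*{Plan of the article}

Section \ref{reminders} fixes notation and recalls the semi-infinite wedge. In Section \ref{link} we define $\pi(\lambda,\gamma)$ and show that the action of $I(1)$ determines that of the positive root vectors up to lower terms. Section \ref{irred} proves Theorem \ref{restriction}; its main step recovers the negative root vectors as well, by means of a lemma on galleries in the apartment. In Section \ref{fam} we find weights for which $\Gamma$ moves $J$, and deduce the other results. Two calculations are left to Appendix \ref{calc}.

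\subsection*{Some remarks}

\begin{rem}
Theorem \ref{restriction} is modelled on the theorems of Curtis \cite{Cur} and Steinberg \cite{Ste} for finite groups of Lie type, and the proof of Lemma \ref{stable} follows Curtis. The finite case uses a lowest weight vector, which does not exist here; Lemma \ref{gallery} takes its place. Highest weight representations of loop groups over arbitrary fields go back to Garland \cite{Gar}. In characteristic $0$, it is a basic fact of the theory of Feigin--Frenkel \cite{FF} and Frenkel--Gaitsgory \cite{FG} that modules of critical level $-n$ vary in families indexed by opers; see \cite{DL} for the centre in characteristic $p$. We use only the quadratic Sugawara operators, at a positive level congruent to $-n$ modulo $p$.
\end{rem}

\begin{rem}
We do not classify the supersingular representations, and the method gives nothing for $n=2$ or for $F$ of characteristic $0$. The condition $n\geq p$ is also a limit of the method: if $n<p$, a positive level divisible by $p-1$ and congruent to $-n$ modulo $p$ is at least $n(p-1)$, which is too large for a suitable weight.
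\end{rem}

\section{Reminders and complements}\label{reminders}

\subsection{General notation}

Let $\Sigma$ be the set of embeddings $\FF_q\to k$ and $\iota\in\Sigma$ the inclusion. We extend each $\tau\in\Sigma$ to $F\to k((t))$ by $\tau(t)=t$. The group $I(1)$ consists of the matrices of $SL_n(\FF_q[[t]])$ that are upper unipotent modulo $t$. We denote by $T$ the diagonal torus of $SL_n$ and by $Z$ the centre of $GL_n(F)$.

\subsection{Data from the building}

The standard apartment is $\{x\in\RR^n:\sum x_a=0\}$. Its affine \emph{roots} are the functions $\beta(x)=x_a-x_b+r$, with $a\neq b$ and $r\in\ZZ$, and their zero sets are the \emph{walls}. A root is positive if it is positive on the alcove $C_0=\{x_1>\dots>x_n>x_1-1\}$; equivalently, its height $\hgt\beta=nr+b-a$ is positive. The simple roots are $\alpha_i=x_i-x_{i+1}$ ($1\leq i<n$) and $\alpha_0=x_n-x_1+1$.

The reflections $s_i$ generate the affine Weyl group $W$, which contains the translations by the coroot lattice and permutes the alcoves simply transitively. The common facet of $wC_0$ and $ws_iC_0$ is said to have \emph{type $i$}. Since $n\geq3$, the $s_i$ are all conjugate in $W$. Hence \emph{every wall contains a facet of each type}.

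For $\beta$ as above, let $x_\beta(c)=1+ct^rE_{ab}$, and put $n_i=x_{\alpha_i}(1)x_{-\alpha_i}(-1)x_{\alpha_i}(1)$.

\subsection{Reminders on representation theory}\label{repth}

A non-zero smooth representation $\pi$ of $G$ over $k$ satisfies $\pi^{I(1)}\neq0$, because $I(1)$ is a pro-$p$ group. If $\pi^{I(1)}$ has finite dimension $m$, then $\pi|_{I(1)}$ embeds in $C^\infty(I(1),k)^m$, so $\pi$ is admissible.

The Hecke algebra $\mathcal{H}=k[I(1)\backslash G/I(1)]$ is generated by $T(\FF_q)$ and by elements $T_i$ ($i\in\ZZ/n$) which act on $\pi^{I(1)}$ as $\sum_{c\in\FF_q}x_{\alpha_i}(c)n_i$. Its \emph{trivial} and \emph{sign} characters are trivial on $T(\FF_q)$ and send every $T_i$ to $0$ and to $-1$ respectively. We use the following consequence of \cite[Theorem 5.14]{Oll} and \cite[Theorem 5.3]{OV}.

\begin{prop}\label{criterion}
Let $\pi$ be an irreducible admissible representation of $G$. If $\pi^{I(1)}$ is a character of $\mathcal{H}$ other than the trivial and sign characters, then $\pi$ is supersingular.
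\end{prop}

By \cite{AHHV}, an irreducible admissible representation is supersingular if and only if it is not a subquotient of the parabolic induction of an irreducible admissible representation of a proper Levi subgroup.

\subsection{The semi-infinite wedge}\label{wedge}

We recall the constructions of \cite{KP} and \cite[Chapter 14]{Kac}, which are defined over $\ZZ$.

For a ring $R$, let $H=R((t))^n$, with standard basis $(\varepsilon_a)$. Put $b_{a-nr}=t^r\varepsilon_a$, and let $H_j$ be the closed span of the $b_i$ with $i\leq j$. The module $\Phi_R$ is free on the monomials $b_{i_1}\wedge b_{i_2}\wedge\cdots$, where $i_1>i_2>\cdots$ and, for some $j$, $i_s=j-s+1$ for all large $s$. The \emph{height} of such a monomial is $\sum_s(i_s-j+s-1)\geq0$. The monomials of height $0$ are the $\varphi_j=b_j\wedge b_{j-1}\wedge\cdots$. Heights are added in tensor products.

\subsubsection{The Lie algebra}
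The matrix $t^rE_{ab}$ acts on $\Phi_R$ by the Leibniz rule, the action of $E_{aa}$ being normalised so as to kill $\varphi_0$. The resulting operator $E_{ab}(r)$ on $\Phi_R^{\otimes\ell}$ lowers the height by $nr+b-a$, and
\begin{equation}\label{bracket}
[E_{ab}(r),E_{cd}(s)]=\delta_{bc}E_{ad}(r+s)-\delta_{ad}E_{cb}(r+s)+\ell r\,\delta_{r+s,0}\,\delta_{bc}\delta_{ad}.
\end{equation}
Write $e_\beta=E_{ab}(r)$ for $\beta=x_a-x_b+r$, and set
$$e_i=e_{\alpha_i},\qquad f_i=e_{-\alpha_i},\qquad h_i(r)=E_{ii}(r)-E_{i+1,i+1}(r).$$
Let $\fg$ be the Lie algebra spanned over $k$ by the identity, the $e_\beta$ and the $h_i(r)$. It decomposes as $\fn^-\oplus\fh\oplus\fn^+$, the three parts raising, preserving and lowering the height. Every $h_i(r)$ with $r\neq0$ is a bracket of two root vectors of the same sign as $r$. Since $n\geq3$, every positive non-simple root is a sum of two positive roots. By \eqref{bracket}, it follows that the $e_i$ generate $\fn^+$ and the $f_i$ generate $\fn^-$.

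The space $\Phi_\QQ^{\otimes\ell}$ is an integrable module of level $\ell$ for affine $\fsl_n$. The tensor products of monomials are weight vectors, and the divided powers $e_\beta^{(m)}=e_\beta^m/m!$ preserve $\Phi_\ZZ^{\otimes\ell}$. Thus $\Phi_k^{\otimes\ell}$ is graded by affine weights, and we let $x_\beta(c)$ act on it by $\sum_mc^me_\beta^{(m)}$. The operator $n_i$ then permutes the weight spaces according to $s_i$ and conjugates $e_\beta$ into $\pm e_{s_i\beta}$.

If $\lambda=\Lambda_{j_1}+\dots+\Lambda_{j_\ell}$ with $0\leq j_s<n$, the vector $v=\varphi_{j_1}\otimes\dots\otimes\varphi_{j_\ell}$ has weight $\lambda$ and is killed by $\fn^+$. The theory of $\fsl_2$ gives
\begin{equation}\label{sl2}
n_iv=\pm f_i^{(\lambda_i)}v,\qquad e_i^{(\lambda_i)}n_iv=\pm v,\qquad e_i^{(m)}n_iv=0\quad(m>\lambda_i).
\end{equation}

\subsubsection{The group}
Take $R=k$. The space $\Phi_k$ is a simple module, with only scalar endomorphisms, for the Clifford algebra generated by the exterior products with elements of $H$ and the contractions with continuous linear forms. Every bicontinuous $k$-linear automorphism $g$ of $H$ has a \emph{lift} $\tilde g\in GL(\Phi_k)$ that induces on the Clifford algebra the automorphism defined by $g$. The lift is unique up to $k^\times$. The same holds over any field, compatibly with extension of scalars. We use four properties of lifts.
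\begin{enumerate}
\item[(i)] The operator $\sum_mc^me_\beta^{(m)}$ is a lift of $x_\beta(c)$.
\item[(ii)] If $gH_j=H_j$, then $\tilde g$ preserves the line $k\varphi_j$.
\item[(iii)] If $g$ is \emph{unitriangular}, that is, $gb_i\in b_i+H_{i-1}$ for all $i$, then applying $g$ to each factor of a monomial defines a lift, which we again denote by $g$. The operator $g-1$ strictly lowers the height. If $gb_i\in b_i+H_{i-h-1}$ for all $i$, then $g$ fixes the vectors of height at most $h$.
\item[(iv)] An element $x\in\fsl_n(k((t)))$ acts by a sum $\hat x$ of elements of $\fg$ that is finite on each vector. If $g$ normalises $\fsl_n(k((t)))$, then $\tilde g\hat x\tilde g^{-1}-\widehat{gxg^{-1}}$ commutes with the Clifford algebra, so it is a scalar. Hence $\tilde g$, acting diagonally, permutes the $\fg$-submodules of $\Phi_k^{\otimes\ell}$.
\end{enumerate}

For $u\in1+tk[[t]]$, let $d(u)=\diag(u,1,\dots,1)$. For $\sigma\in t+t^2k[[t]]$, let $c(\sigma)$ be the substitution $t\mapsto\sigma$ on $H$. These automorphisms generate the group $\Gamma$. The elements of $\Gamma$ are unitriangular, and they normalise $SL_n(k((t)))$ and its Lie algebra.

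\section{Link between representations of the loop algebra and of $SL_n(F)$}\label{link}

Until the end of Section \ref{irred}, we fix a suitable weight $\lambda$ of level $\ell$ and the vector $v\in\Phi_k^{\otimes\ell}$ attached to it. We write $v^*(y)$ for the coefficient of $v$ in a vector $y$.

\subsection{The modules $V$ and $J$}

Put
$$V=U(\fg)v=U(\fn^-)v,\qquad J=\{y\in V:\ v^*(U(\fg)y)=0\}.$$
Then $J$ is the largest submodule of $V$ contained in $\ker v^*$. It is graded by weights, and it contains every proper graded submodule of $V$.

\begin{lm}\label{primitive}
The vectors of $V/J$ killed by $e_\beta$ for all $\beta>0$ are the multiples of $v$.
\end{lm}

\begin{proof}
These vectors form a graded subspace. If $y$ is one of them and is a weight vector of positive height, then $U(\fg)y=U(\fn^-)y$ lies in $\ker v^*$. Hence $y=0$ in $V/J$.
\end{proof}

\begin{lm}\label{stable}
The space $V$ is stable under $\Gamma$. For every $\gamma\in\Gamma$, both $V$ and $\gamma J$ are stable under the lifts of the elements of $SL_n(k((t)))$.
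\end{lm}

\begin{proof}
By (iv), we have $\tilde gV=U(\fg)\tilde gv$ for $g$ in either group, so $V$ is stable as soon as $\tilde gv\in V$. This is clear for $\Gamma$, which fixes $v$. The group $SL_n(k((t)))$ is generated, as a monoid, by its Iwahori subgroup and the $n_i$. The Iwahori subgroup preserves $kv$ by (ii), and $n_iv=\pm f_i^{\lambda_i}v/\lambda_i!$ lies in $V$ because $\lambda_i<p$.

The submodule $n_iJ$ is graded and proper, so it lies in $J$. If $\beta<0$, then $v^*\circ x_\beta(c)=v^*$, so the submodule $x_\beta(c)J$ lies in $\ker v^*$ and hence in $J$. These elements generate a subgroup that contains every $x_\beta(c)$ and is therefore dense in $SL_n(k((t)))$. By (iii), each vector is fixed by a congruence subgroup. So $J$ is stable under all lifts. The same holds for $\gamma J$, since $\gamma$ normalises $SL_n(k((t)))$.
\end{proof}

\subsection{The representations $\pi(\lambda,\gamma)$}\label{defpi}

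Set
$$\bV=\bigotimes_{\tau\in\Sigma}V,\qquad\bv=\bigotimes_{\tau\in\Sigma}v,\qquad\bJ=\ker\Big(\bV\to\bigotimes_{\tau\in\Sigma}V/J\Big).$$
For $x\in\fg$, let $x^\tau$ denote $x$ acting on the factor indexed by $\tau$.

Let $g\in G$, and choose a lift $\tilde g$ over $\FF_q$. Extending scalars along $\tau$ gives a lift $\tau(\tilde g)$ of $\tau(g)$, and we let $g$ act on $\bV$ by $\bigotimes_\tau\tau(\tilde g)^{\otimes\ell}$. Multiplying $\tilde g$ by $c\in\FF_q^\times$ multiplies this operator by $N_{\FF_q/\FF_p}(c)^\ell$, which equals $1$ because $p-1$ divides $\ell$. We thus obtain a representation of $G$ on $\bV$. By (iii), it is smooth and $\bv$ is fixed by $I(1)$.

An element $\gamma=(\gamma_\tau)\in\Gamma^\Sigma$ acts on $\bV$ factor by factor. By Lemma \ref{stable}, the subspace $\gamma\bJ$ is stable under $G$, and we define
$$\pi(\lambda,\gamma)=\bV/\gamma\bJ=\bigotimes_\tau V/\gamma_\tau J.$$
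The image of $\bv$ in this quotient is non-zero, since $\gamma\bv=\bv\notin\bJ$.

The representation $\bV$ and the subspace $\bJ$ are defined over $\FF_q$. So $\pi(\lambda,\gamma)$ is defined over $\FF_q$ whenever $\gamma$ is, and the conjugate of $\pi(\lambda,\gamma)$ by $\theta\in\Aut(k/\FF_q)$ is $\pi(\lambda,\theta\gamma)$.

\subsection{Leading terms}

The \emph{leading term} of a non-zero vector of $\bV$ is its non-zero component of greatest height. For a subspace $Y\subset\bV$, let $\gr Y$ be the span of the leading terms of its non-zero elements. Induction on the height shows that $\gr Y=\bV$ implies $Y=\bV$. Since $\gamma-1$ lowers the height, we also have $\gr(\gamma\bJ)=\bJ$.

\begin{lm}\label{leading}
Let $\beta>0$ and $\tau\in\Sigma$, and put
$$\xi_{\beta,\tau}=-\sum_{c\in\FF_q^\times}\tau(c)^{-1}\big(x_\beta(c)-1\big)\in k[I(1)].$$
If $y\in\bV$ has leading term $y_h$ of height $h$, then $\xi_{\beta,\tau}\,y-e_\beta^\tau y_h$ is a sum of terms of height less than $h-\hgt\beta$. In particular, if $Y$ is stable under $I(1)$, then $\gr Y$ is stable under $x^\tau$ for all $x\in\fn^+$ and all $\tau$.
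\end{lm}

\begin{proof}
The element $x_\beta(c)-1$ acts as $\sum_{\tau'}\tau'(c)e_\beta^{\tau'}$ plus operators that lower the height by at least $2\hgt\beta$. Distinct embeddings define distinct characters of $\FF_q^\times$, so $\sum_c\tau(c)^{-1}\tau'(c)=-\delta_{\tau\tau'}$.
\end{proof}

\section{Irreducibility and supersingularity of $\pi(\lambda,\gamma)$}\label{irred}

\subsection{$I(1)$-invariants}

\begin{prop}\label{invariants}
The space $\pi(\lambda,\gamma)^{I(1)}$ is the line spanned by $\bv$.
\end{prop}

\begin{proof}
Take a non-zero invariant class, and a representative $y\in\bV$ whose leading term $y_h$ has the smallest possible height. Then $y_h\notin\gr(\gamma\bJ)=\bJ$. Invariance gives $\xi_{\beta,\tau}\,y\in\gamma\bJ$, so $e_\beta^\tau y_h\in\bJ$ for all $\beta>0$ and all $\tau$, by Lemma \ref{leading}. By Lemma \ref{primitive}, applied to each factor, the class of $y_h$ in $\bigotimes_\tau V/J$ is a non-zero multiple of $\bv$. Hence $h=0$ and $y\in k\bv$.
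\end{proof}

\subsection{A lemma on galleries}

Fix $j$ with $\lambda_j=0$. We say that the step from an alcove $C$ to an adjacent alcove $C'$ is \emph{allowed} in either of two cases: their common facet has type $j$, or $C$ and $C_0$ lie on the same side of the wall containing that facet.

\begin{lm}\label{gallery}
For every alcove $C$ and every $i\in\ZZ/n$, there is a gallery of allowed steps from $C$ to an alcove on which $\alpha_i<0$.
\end{lm}

\begin{proof}
The walls through the origin cut the apartment into Weyl chambers. Let $D$ be the chamber containing $C$, let $R_D$ be the set of linear roots that are positive on $D$, and let $\alpha\in R_D$ be simple for $D$. We first show that an allowed gallery leads from $C$ into $s_\alpha D$.

The alcove $C$ lies in a strip $r<\alpha<r+1$, with $r\geq0$. The wall $\alpha=r$ contains a facet of type $j$; let $B$ be the alcove of the strip bounded by this facet. Choose $\mu$ in the coroot lattice with $\alpha(\mu)=0$ and $\alpha'(\mu)>0$ for all $\alpha'\in R_D\setminus\{\alpha\}$. Translation by $\mu$ preserves the strip and the types of facets. Replacing $B$ by $B+N\mu$ with $N$ large, we may assume that each $\alpha'\in R_D\setminus\{\alpha\}$ takes greater values on $B$ than on $C$.

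A minimal gallery from $C$ to $B$ crosses only the walls separating them, each once. These walls have the form $\alpha'=s$ with $\alpha'\in R_D\setminus\{\alpha\}$ and $s\geq1$, and they are crossed from the side $\alpha'<s$. Since $|\alpha'|<1$ on $C_0$, all these steps are allowed. We then cross the chosen facet of type $j$. The alcove reached lies in the strip $r-1<\alpha<r$, and every $\alpha'\in R_D\setminus\{\alpha\}$ is positive on it. After $r+1$ such moves we are in $s_\alpha D$.

By repeating this we can reach every Weyl chamber. If $i\neq0$, any alcove of the antidominant chamber will do. If $i=0$, we go to the dominant chamber, in which $\alpha_0$ is negative on every alcove other than $C_0$. Should we arrive at $C_0$, we add the allowed step to $s_0C_0$.
\end{proof}

\subsection{Generation by the highest weight vector}

\begin{prop}\label{generation}
The vector $\bv$ generates the representation $\bV$ of $G$.
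\end{prop}

\begin{proof}
For an alcove $C=wC_0$, choose a product $n_w$ of elements $n_i$ representing $w$, and put
$$v_C=n_wv,\qquad M(C)=U(\fn^+)v_C\subset V.$$
By (ii), the line $kv_C$ does not depend on the choice of $n_w$.

Let $Y$ be the subrepresentation generated by $\bv$. It contains the homogeneous vectors $n_w\bv=\bigotimes_\tau v_C$. By Lemma \ref{leading}, $\gr Y$ therefore contains
$$X=\sum_C\ \bigotimes_{\tau}M(C),$$
and it suffices to prove that $X=\bV$. We use two properties of the spaces $M(C)$.

\smallskip
(a) \emph{If the step from $C$ to $C'$ is allowed, then $M(C)\subset M(C')$.} Write $C=wC_0$, $C'=ws_iC_0$ and $\beta=w\alpha_i$. By \eqref{sl2},
$$e_\beta^{\lambda_i}\,n_wn_iv=\pm\,n_w\,e_i^{\lambda_i}n_iv=\pm\,\lambda_i!\,v_C,$$
and $\lambda_i!\neq0$ in $k$. If $i=j$, this says that $kv_{C'}=kv_C$. Otherwise the root $\beta$, being positive on $C$, is positive on $C_0$. Then $e_\beta\in\fn^+$, and again $v_C\in M(C')$.

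\smallskip
(b) \emph{If $\alpha_i<0$ on $C$, then $M(C)$ is stable under $f_i$.} Write $C=wC_0$. The root $-w^{-1}\alpha_i$ is positive, so $f_iv_C=\pm n_we_{-w^{-1}\alpha_i}v=0$. Comparing heights gives $[f_i,\fn^+]\subset\fh\oplus\fn^+$. As $v_C$ is an eigenvector for $\fh$, the assertion follows.

\smallskip
Fix $i$. By (a) and Lemma \ref{gallery}, the sum defining $X$ may be restricted to the alcoves on which $\alpha_i<0$. By (b), $X$ is then stable under $f_i^\tau$ for every $\tau$. This holds for all $i$, the $f_i$ generate $\fn^-$, and $X$ contains $\bv$. Hence $X\supset\bigotimes_\tau U(\fn^-)v=\bV$.
\end{proof}

\subsection{Proof of Theorem \ref{restriction}}

By Proposition \ref{invariants} and Section \ref{repth}, $\pi(\lambda,\gamma)$ is admissible and each of its non-zero subrepresentations contains $\bv$. It is therefore irreducible, by Proposition \ref{generation}.

We compute the action of $\mathcal{H}$ on $\bv$ in $\bV$ itself, so that the result does not depend on $\gamma$. For $c\in\FF_q^\times$, the element $\alpha_i^\vee(c)\in T(\FF_q)$ acts by $N_{\FF_q/\FF_p}(c)^{\lambda_i}$. By \eqref{sl2},
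$$T_i\bv=\sum_{0\leq m_\tau\leq\lambda_i}\Big(\sum_{c\in\FF_q}\prod_\tau\tau(c)^{m_\tau}\Big)\bigotimes_\tau e_i^{(m_\tau)}n_iv.$$
The inner sum is $\sum_cc^m$, where $m\in[0,q-1]$ has the $m_\tau$ as its digits in base $p$. It vanishes unless $m=q-1$. Hence $T_i\bv=\pm\bv$ if $\lambda_i=p-1$, and $T_i\bv=0$ otherwise.

This character is not the sign character, since $T_j\bv=0$. To see that it is not trivial, take $i$ with $\lambda_i\neq0$: either $\lambda_i=p-1$ and $T_i\bv\neq0$, or $\alpha_i^\vee(\FF_q^\times)$ acts non-trivially. Proposition \ref{criterion} completes the proof of (1).

By Proposition \ref{invariants}, an isomorphism $\pi(\lambda,\gamma)\to\pi(\lambda,\gamma')$ can be scaled so as to send $\bv$ to $\bv$. By Proposition \ref{generation} it then commutes with the two projections from $\bV$, so $\gamma\bJ=\gamma'\bJ$. Intersecting with $v\otimes\dots\otimes V\otimes\dots\otimes v$ gives $\gamma_\tau J=\gamma'_\tau J$ for each $\tau$. The converse is clear. \qed

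\section{Families of supersingular representations}\label{fam}

We now assume that $n\geq p$ and $(n,p)\neq(3,2)$. For $u\in1+tk[[t]]$, put
$$\gamma(u)=\begin{cases}d(u)&\text{if }p\mid n,\\ c(tu)&\text{if }p\nmid n.\end{cases}$$
In both cases these elements form a subgroup of $\Gamma$. The next two subsections prove the following statement.

\begin{prop}\label{moves}
There is a suitable weight $\lambda$ with the following property: if $u\equiv1+at^N \pmod{t^{N+1}}$, with $a\in k^\times$, $N\geq1$ and $N\equiv1\pmod p$, then $\gamma(u)J\neq J$.
\end{prop}

\subsection{The case where $p$ divides $n$}

Take $\lambda=(p-1)\Lambda_0$, so that $v=\varphi_0^{\otimes\ell}$ with $\ell=p-1$. Since $p\mid n$, the operator
$$\zeta=\sum_{b=1}^nE_{bb}(-N)=\sum_{i=1}^{n-1}i\,h_i(-N)$$
belongs to $\fg$, and it is central by \eqref{bracket}. So $\zeta v$ is killed by $\fn^+$. It has positive height, hence lies in $J$ by Lemma \ref{primitive}.

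The vector $\zeta\varphi_0$ is the sum, for $-nN<i\leq0$, of the wedges obtained from $\varphi_0$ by replacing $b_i$ with $b_{i+nN}$. The automorphism $d(u)$ fixes $b_m$ if $m\not\equiv1\pmod n$, and otherwise sends it to $b_m+ab_{m-nN}$ plus terms of smaller index. Each of the $N$ wedges with $i\equiv1\pmod n$ therefore contributes $a$ to the coefficient of $\varphi_0$ in $d(u)\zeta\varphi_0$, and the others contribute $0$. Thus
$$v^*\big(d(u)\zeta v\big)=\ell Na\neq0,$$
and $d(u)J\neq J$.

\subsection{The case where $p$ does not divide $n$}\label{critical}

Let $\omega_1,\dots,\omega_{n-1}$ be the fundamental weights of $\fsl_n$ and $\rho$ their sum, and normalise the scalar product so that roots have square $2$. Put
$$\bar\lambda=\sum_{i=1}^{n-1}\lambda_i\omega_i,\qquad s(\lambda)=\tfrac12(\bar\lambda,\bar\lambda+2\rho).$$
For a power series $\sigma(z)$, let $\sigma^{[m]}$ be its $m$-th divided (Hasse) derivative. The next two lemmas are proved in Appendix \ref{calc}.

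\begin{lm}\label{sugawara}
Suppose that $p\nmid n$ and $p\mid\ell+n$. Then $s(\lambda)\in\ZZ_{(p)}$, and there are vectors $y_r\in J$ ($r\geq1$) such that, for every $\sigma\in t+t^2k[[t]]$,
\begin{equation}\label{theta}
\frac{s(\lambda)}{z^2}+\sum_{r\geq1}v^*\big(c(\sigma)^{-1}y_r\big)z^{r-2}
=s(\lambda)\Big(\frac{\sigma'}{\sigma}\Big)^2+\frac{\ell(n^2-1)}2\bigg(\frac{\sigma^{[3]}}{\sigma'}-\Big(\frac{\sigma^{[2]}}{\sigma'}\Big)^2\bigg)
\end{equation}
in $k((z))$, where $\sigma=\sigma(z)$ on the right.
\end{lm}

\begin{lm}\label{weight}
Suppose that $n>p$, $p\nmid n$ and $(n,p)\neq(3,2)$. There is a suitable weight $\lambda$ such that $p\mid\ell+n$ and $s(\lambda)\not\equiv0\pmod p$.
\end{lm}

Take such a weight, and let $\sigma=tu=t+at^{N+1}+\cdots$. If $c(\sigma)J=J$, then every $v^*(c(\sigma)^{-1}y_r)$ vanishes, and the right-hand side of \eqref{theta} equals $s(\lambda)z^{-2}$. We check that this is not the case.

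If $p$ is odd, the coefficient of $z^{N-2}$ on the right is
$$a\Big(2N\,s(\lambda)+\frac{\ell(n^2-1)}2\binom{N+1}3\Big).$$
The second term in the bracket vanishes: for $p\geq5$ because $N\equiv1\pmod p$, and for $p=3$ because $3\mid n^2-1$. The coefficient is thus $2a\,s(\lambda)\neq0$.

If $p=2$, then $(n^2-1)/2$ is even, and the right-hand side is
$$s(\lambda)\big(z^{-1}+u'/u\big)^2=s(\lambda)\big(z^{-2}+a^2z^{2N-2}+\cdots\big).$$
This completes the proof of Proposition \ref{moves}.

\subsection{Proof of Theorem \ref{families}}

Fix $\lambda$ as in Proposition \ref{moves}. For $a=(a_i)_{i\geq0}\in k^{\NN}$, put
$$u_a=1+\sum_{i\geq0}a_it^{1+pi}.$$
Let $\gamma_a\in\Gamma^\Sigma$ have component $\gamma(u_a)$ at $\iota$ and $1$ elsewhere, and set $\pi_a=\pi(\lambda,\gamma_a)$.

(1) Suppose that $a$ and $a'$ first differ at the index $i$, and let $N=1+pi$. Then $\gamma(u_a)^{-1}\gamma(u_{a'})=\gamma(u)$ with $u\equiv1+(a'_i-a_i)t^N\pmod{t^{N+1}}$. Proposition \ref{moves} gives
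\begin{equation}\label{distinct}
\gamma(u_a)J\neq\gamma(u_{a'})J,
\end{equation}
and we conclude by Theorem \ref{restriction}.

(2) This follows from Section \ref{defpi}.

(3) Suppose that $\pi_a$ is defined over a finitely generated subfield $k_0$ of $k$, which we may assume to contain $\FF_q$. For $\theta\in\Aut(k/k_0)$ we have $\pi_{\theta a}\simeq\pi_a$, hence $\theta a=a$. So the $a_i$ lie in the perfect closure of $k_0$. This field meets $\FFF_p$ in a finite field, so the $a_i$ do not generate $\FFF_p$.

(4) If the kernel were finitely generated, then so would be its image $\gamma_a\bJ$ under the surjection $\textup{c-ind}_{I(1)}^G\mathbf{1}\to\bV$. Choose finitely many generators of $\gamma_a\bJ$. By (iii), they are fixed by $\gamma_{a'}\gamma_a^{-1}$ for every $a'$ that agrees with $a$ in sufficiently many initial terms. Then $\gamma_a\bJ\subset\gamma_{a'}\bJ$, so $\pi_a\simeq\pi_{a'}$ by irreducibility. This contradicts (1). \qed

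\subsection{Passing to $GL_n(F)$}

The centre of $G$ acts on all the $\pi_a$ by the same character. We extend it to a smooth character of $Z$ and regard each $\pi_a$ as a representation of $ZG=\det^{-1}((F^\times)^n)$. This subgroup of $GL_n(F)$ is closed, normal and cocompact. The product map $Z\times G\to ZG$ is open by the open mapping theorem, so $\pi_a$ is smooth for $ZG$.

The smooth induction $\Ind_{ZG}^{GL_n(F)}\pi_a$ is non-zero, and it is admissible because $ZG$ is cocompact. It therefore contains an irreducible admissible subrepresentation $\Pi_a$. By Frobenius reciprocity, $\pi_a$ is a quotient of $\Pi_a|_G$.

\begin{proof}[Proof of Corollary \ref{gln}]
Take $k=\FFF_p$. As $p\nmid n$, the subgroup $ZG$ is open of finite index, so $\Pi_a|_G$ is a finite direct sum of conjugates of $\pi_a$. Hence the map sending $a$ to the class of $\Pi_a$ has finite fibres. If $\Pi_a$ is defined over a finite field, then $a$ has a finite orbit under $\Aut(\FFF_p/\FF_q)$. This fails when the $a_i$ generate $\FFF_p$.

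Suppose that $\Pi_a$ is a subquotient of $\Ind_P^{GL_n(F)}\eta$, where $P$ is a proper parabolic subgroup and $\eta$ is an irreducible admissible representation of its Levi quotient $M$. As $Z(M\cap G)$ is open and normal of finite index in $M$, the restriction of $\eta$ to $M\cap G$ is a finite sum of irreducible admissible representations. Then $\pi_a$ is a subquotient of the parabolic induction to $G$ of one of them, which contradicts its supersingularity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{packets}]
Let $u\in1+t\FF_q[[t]]$ and $\delta_u=(d(\tau u))_\tau\in\Gamma^\Sigma$. Conjugation by $\delta_u$ on $\bV$ takes the action of $g\in G$ to that of $d(u)gd(u)^{-1}$. So $\pi(\lambda,\delta_u)$ is the conjugate of $\pi_0=\bV/\bJ$ by $d(u)\in GL_n(F)$. By \eqref{distinct} and Theorem \ref{restriction}, the conjugates by the $d(u_a)$, $a\in\FF_q^{\NN}$, are pairwise non-isomorphic. This proves (1).

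Suppose that a smooth representation of $GL_n(F)$ contains $\pi_0$. Then $\bv$ is fixed by $d=d(1+t^{1+pi})$ for all large $i$. As $\bv$ generates $\pi_0$ and $d$ normalises $G$, the element $d$ preserves $\pi_0$. So $\pi_0$ is isomorphic to its conjugate by $d$, which we have just excluded. This proves (2).

If $\Pi_0|_G$ had an irreducible subrepresentation, it would be the sum of the translates of that subrepresentation, hence semisimple. Its quotient $\pi_0$ would then embed in it, contrary to (2). This proves (3).
\end{proof}

\subsection{Towards a mod $p$ Langlands correspondence?}

Take $k=\FFF_p$. A continuous semisimple representation of the absolute Galois group of $F$ over $k$ is tame, and the tame quotient is topologically finitely generated. There are therefore only countably many such representations. In the situation of Corollary \ref{gln}, any map from supersingular representations of $GL_n(F)$, or from supersingular packets of $SL_n(F)$, to semisimple Galois representations or their projectivisations must have an uncountable fibre. This remains true if one keeps only the packets whose members have a single line of $I(1)$-invariants. So the bijection of \cite{Abd} has no direct analogue for these groups.

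What separates the $\pi_a$ when $p\nmid n$ is the right-hand side of \eqref{theta}, which transforms like a projective connection on the formal punctured disc. By analogy with \cite{FG}, this suggests that a parameter in equal characteristic should include an oper. We do not attempt to make this precise.

\appendix

\section{Calculations of Section \ref{critical}}\label{calc}

\subsection{Proof of Lemma \ref{sugawara}}

We first work in characteristic $0$. For $X\in\fsl_n$, put $X(z)=\sum_rX(r)z^{-r-1}$. Let $(X_\kappa)$ and $(X^\kappa)$ be dual bases for the trace form. The Sugawara operators are defined by
$$S(z)=\sum_rS_rz^{-r-2}=\tfrac12\sum_\kappa{:}X_\kappa(z)X^\kappa(z){:}\,.$$
The operator $S_r$ lowers the height by $nr$, and by \cite[\S12.8]{Kac},
\begin{equation}\label{commutator}
[S_r,X(m)]=-(\ell+n)\,m\,X(r+m),\qquad S_0v=s(\lambda)v.
\end{equation}
In terms of our generators,
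$$S(z)=\sum_{a<b}{:}E_{ab}(z)E_{ba}(z){:}-\sum_i\frac{i(n-i)}2\,\partial_zh_i(z)+\frac12\sum_{i,i'}(\omega_i,\omega_{i'})\,{:}h_i(z)h_{i'}(z){:}\,,$$
where $(\omega_i,\omega_{i'})=i(n-i')/n$ for $i\leq i'$. Group the equal terms indexed by $(i,i')$ and $(i',i)$. All coefficients then lie in $\ZZ_{(p)}$, because $p\nmid n$ and because $i(n-i)$ is even when $n$ is odd. Hence $s(\lambda)\in\ZZ_{(p)}$, and $S_{-r}v$ has a reduction $y_r\in V$. Since $p\mid\ell+n$, formula \eqref{commutator} shows that $y_r$ is killed by $\fn^+$. For $r\geq1$, Lemma \ref{primitive} gives $y_r\in J$.

Now let $\sigma=t+a_1t^2+a_2t^3+\cdots$ have indeterminate coefficients over $\QQ$. By (iv), conjugation by $c(\sigma)$ takes the operator of $X\otimes f$ to that of $X\otimes(f\circ\sigma)$ plus a scalar. For fixed $f$, this scalar is an $\fsl_n$-invariant linear form in $X$, so it is zero. Equivalently,
$$c(\sigma)^{-1}X(z)\,c(\sigma)=\sigma'(z)\,X(\sigma(z)).$$
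The field $2S(z)$ is the value at $w=z$ of
$$\sum_\kappa X_\kappa(w)X^\kappa(z)-\frac{\ell(n^2-1)}{(w-z)^2},$$
and Taylor expansion gives
$$\Big[\frac{\sigma'(w)\sigma'(z)}{(\sigma(w)-\sigma(z))^2}-\frac1{(w-z)^2}\Big]_{w=z}=\frac{\sigma^{[3]}}{\sigma'}-\Big(\frac{\sigma^{[2]}}{\sigma'}\Big)^2 .$$
We obtain the usual Schwarzian transformation law:
$$c(\sigma)^{-1}S(z)\,c(\sigma)=\sigma'(z)^2S(\sigma(z))+\frac{\ell(n^2-1)}2\bigg(\frac{\sigma^{[3]}}{\sigma'}-\Big(\frac{\sigma^{[2]}}{\sigma'}\Big)^2\bigg).$$
Apply both sides to $v=c(\sigma)v$ and take the coefficient of $v$, using $v^*(S(z)v)=s(\lambda)z^{-2}$. The result is \eqref{theta}, with $S_{-r}v$ in place of $y_r$. Both sides have coefficients in $\ZZ_{(p)}[a_1,a_2,\dots]$, so the identity specialises to $k$. \qed

\subsection{Proof of Lemma \ref{weight}}

If $p=2$, then $n$ is odd and $n\geq5$. The weight $\lambda=\Lambda_0+\Lambda_1+\Lambda_2$ is suitable, $\ell+n=n+3$ is even, and
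$$s(\lambda)=\frac{3(n^2-3)}{2n}$$
is a $2$-adic unit because $n^2\equiv1\pmod 8$.

Suppose that $p$ is odd, and let $m\in[1,p-1]$ be congruent to $n$ modulo $p$, so that $n-m\geq p$. For $m\leq a\leq n-1$, consider
$$\lambda^{(a)}=(p-2)\Lambda_0+(p-1)(\Lambda_1+\dots+\Lambda_{m-1})+\Lambda_a.$$
This weight is suitable, and its level $m(p-1)$ is congruent to $-n$ modulo $p$. Using $(\omega_a,2\rho)=a(n-a)$, we find
$$2s(\lambda^{(a)})=A+\frac{n-a}{n}\Big((n+1)a+(p-1)m(m-1)\Big),$$
where $A\in\ZZ_{(p)}$ does not depend on $a$.

Modulo $p$, this is a polynomial in $a$ of degree $2$ if $n\not\equiv-1$. If $n\equiv-1$, then $m=p-1$ and $(p-1)m(m-1)\equiv-2$, so it has degree $1$. In either case it has at most two roots in $\FF_p$. As $a$ runs through all the $p\geq3$ residue classes, some $\lambda^{(a)}$ satisfies $s(\lambda^{(a)})\not\equiv0\pmod p$. \qed

\end{document}
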